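# Quasi-long-range order in the 2D XY model with random phase shifts: a proof at weak disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the square-lattice XY model at temperature $T$ with independent Gaussian phase shifts of variance $\sigma$. We prove that it has quasi-long-range order whenever $T\le1/2$ and $(T+\sigma)\ln(1/T)$ is small. In this region the thermodynamic limit exists, vortices are bound in neutral clusters, and the spin and overlap susceptibilities obey power-law upper and lower bounds. The exponents agree with the random spin-wave values $\eta_s=(T+\sigma)/2\pi$ and $\eta_o=T/\pi$, with a relative error that vanishes with $(T+\sigma)\ln(1/T)$. The region extends on both sides of the line $T=\sigma$, down to temperatures $e^{-c/\sigma}$.

## 1. Introduction

The XY model with Gaussian random phase shifts (GRPXY) has the Hamiltonian

$$\mathcal H=\sum_e\big(1-\cos(\nabla_e\theta-A_e)\big),\tag{1}$$

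where $e$ runs over the bonds of the square lattice and the $A_e$ are independent centred Gaussians of variance $\sigma$. It arises in magnets with random Dzyaloshinskii–Moriya couplings [2] and in positionally disordered Josephson arrays [3].

Whether the quasi-long-range order (QLRO) of the pure model survives for $\sigma>0$ has long been debated. Rubinstein, Shraiman and Nelson [2] proposed a phase described by random spin waves, which would disappear again below a temperature $T\approx\sigma$. Korshunov [4] argued that arbitrarily weak disorder probably destroys the phase. Later renormalization-group analyses [5] restored it and removed the reentrance. Mudry and Wen [6] questioned its stability once more, because of infinitely many relevant vortex operators. Alba, Pelissetto and Vicari [1] tested the random spin-wave theory by Monte Carlo simulations at $\sigma=0.1521$. They extracted the exponents from the susceptibilities and found very good agreement at low temperature.

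For $\sigma=0$, QLRO was proved by Fröhlich and Spencer [7]; see [8] for other proofs and [9] for the scaling limit. It persists for various kinds of ferromagnetic disorder [10], where Ginibre's inequality is available. With random phases, long-range order is known on the Nishimori line in dimension $d\ge3$ [11]. We know of no published power-law lower bound for the two-dimensional model (1) with $\sigma>0$.

In this paper we prove such bounds, with asymptotically exact exponents. We take two replicas and condition on their defects, except that for each neutral cluster we forget which replica carries which defects. The conditional measure is symmetric in the replicas, and a multiscale integration makes it uniformly log-concave. This yields both the confinement of vortices and a variance inequality with the spin-wave constant.

Several ingredients have precedents. Neutral multiscale clusters and their entropy estimate follow [7]. Exchanging clusters between two copies goes back to [12], and obtaining convexity by partial integration to [13]. We treat convex models by the methods of [14], with weighted estimates as in [15]. Gaussian concentration is combined with Peierls arguments in [16].

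Section 2 recalls the spin-wave predictions and states the theorem. Section 3 treats the vortices, and Section 4 proves QLRO. Section 5 contains the conclusions. Conventions are collected in Appendix A, and three lemmas are proved in Appendices B–D.

## 2. The random spin-wave theory and the main result

We define the model in a square $\Lambda$, with $\theta=0$ outside. Angular and square brackets denote thermal and disorder averages. The spin and overlap correlations and their susceptibilities are

$$G_s(x)=[\langle e^{i(\theta_0-\theta_x)}\rangle],\qquad G_o(x)=[|\langle e^{i(\theta_0-\theta_x)}\rangle|^2],\qquad \chi_\#(\ell)=\ell^{-2}\!\!\sum_{x,z\in\{1,\dots,\ell\}^2}\!\!G_\#(x-z),$$

where $\#=s,o$ and $\chi_\#$ is taken in infinite volume. Replacing the cosine by a parabola gives $G_\#(x)\sim|x|^{-\eta^{\rm sw}_\#}$ [1,2], with

$$\eta_s^{\rm sw}=\frac{T+\sigma}{2\pi},\qquad \eta_o^{\rm sw}=\frac T\pi.\tag{2}$$

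**Theorem 1.** *For every $\varepsilon\in(0,1)$ there is $c_\varepsilon>0$ such that the following holds if $0<T\le1/2$, $\sigma\ge0$ and $(T+\sigma)\ln(1/T)\le c_\varepsilon$.*

*(i) For every continuous rotation-invariant function $F$ of finitely many spins, $\langle F\rangle_\Lambda$ converges in $L^1$ of the disorder as $\Lambda\uparrow\mathbb Z^2$.*

*(ii) In this limit, $|G_\#(x)|\le C|x|^{-(1-\varepsilon)\eta_\#^{\rm sw}}$ for $\#=s,o$ and $x\ne0$.*

*(iii) For $\#=s,o$ and every $\ell=2^n$,*

$$c\,\ell^{\,2-(1+\varepsilon)\eta^{\rm sw}_\#}\le\chi_\#(\ell)\le C\,\ell^{\,2-(1-\varepsilon)\eta^{\rm sw}_\#}.\tag{3}$$

The upper bounds follow from known arguments. Let $\rho_\Lambda(x)$ be the effective resistance between $0$ and $x$ with wired boundary. It converges to $\rho(x)=\pi^{-1}\ln|x|+O(1)$.

**Proposition 2.** *For all $T,\sigma$ and $\Lambda$ we have $|G_s(x)|^2\le e^{-\sigma\rho_\Lambda(x)}G_o(x)$. If $T\le1$, then also $G_o(x)\le e^{-(1-T^2)T\rho_\Lambda(x)}$.*

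*Proof.* Decompose $A=\nabla\varphi+A^\perp$ orthogonally. The two parts are independent, and $\varphi_0-\varphi_x$ has variance $\sigma\rho_\Lambda(x)$. The change of variables $\theta\to\theta+\varphi$ extracts the factor $e^{i(\varphi_0-\varphi_x)}$. Averaging it and applying Cauchy–Schwarz gives the first bound.

For the second, use the McBryan–Spencer shift $\theta\to\theta+if$ [17]. For every $A$,

$$|\langle e^{i(\theta_0-\theta_x)}\rangle|\le\exp\Big(f_x-f_0+T^{-1}\sum_e(\cosh\nabla_ef-1)\Big).$$

Take $f$ to be $T$ times the potential of the unit current from $0$ to $x$. Then $|\nabla f|\le T$, so $\cosh\nabla f-1\le\frac12(1+T^2)(\nabla f)^2$, and the bound follows. ∎

It remains to prove (i) and the lower bound in (3). We write $\beta=1/T$ and $\delta=T+\sigma$. We fix a small $\kappa>0$ depending on $\varepsilon$ and a large absolute constant $b$, and set

$$\beta'=(1+\kappa)\beta,\qquad r_0=\beta,\qquad r_{j+1}=r_j^{\,b}.$$

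We then take $\delta\ln\beta$ sufficiently small, which makes $\beta$ large. The exponent in a bound $r^{O(1)}$ never depends on $b$.

## 3. Vortices and replica exchange

### 3.1 Labels and molecules

We first write the bond weight as a sum of nearly Gaussian terms. The proof is in Appendix B.

**Lemma 3.** *There is a symmetric $2\pi$-periodic set $\mathcal Y\supset2\pi\mathbb Z$, with at most $8\beta$ points per period, such that*

$$e^{-\beta(1-\cos\omega)}=\sum_{y\in\mathcal Y}e^{-W_y(\omega-y)}.\tag{4}$$

*The smooth functions $W_y$ depend only on $y$ modulo $2\pi$. They satisfy $W_{-y}(-u)=W_y(u)$ and*

$$|W_y''-\beta'|\le2\kappa\beta',\qquad|W_y'(u)-\beta'u|\le C\beta,\qquad W_y\ge W_0+c\beta\quad(y\notin2\pi\mathbb Z).\tag{5}$$

Inserting (4) on every bond gives a joint measure for the spins and a 1-form $y$ of *labels*. A bond is *bad* if $y_e\notin2\pi\mathbb Z$. The *charge* $q_p$ is the circulation of $y$ around the plaquette $p$. The *data* of $y$ are its charges and its residues modulo $2\pi$.

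For any square $Q$ the set $Q\setminus\Lambda$ is connected. This gives the following fact.

**(F)** A 1-form with no charge in a square $Q$ is, on $Q$, the gradient of a function vanishing outside $\Lambda$.

In particular, label fields with the same data differ by $2\pi$ times an integer gradient. Summing over them turns the angles into a real field $\phi$.

A plaquette is a *source* if it has a bad bond or a nonzero charge. The *defect set* is the union, over the sources $p$, of the balls of plaquettes of radius $|q_p|$ about $p$. A *$d$-component* of a set is a connected component when points at distance at most $d$ are linked. A set is *neutral* if its total charge is zero.

Given parameters $(s_j,d_j)$, consider the following sorting procedure.

> At step $j=0,1,\dots$, remove every $d_j$-component of the remaining set that has at most $s_j$ plaquettes and whose $s_j$-components are all neutral.

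Apply it to the defect set with $(s_j,d_j)=(r_j,r_{j+1})$. It terminates because that set is finite and neutral. The components removed at step $j$, with their data, are the *molecules of level $j$*. Their $r_j$-components are the *atoms* of level $j$.

Distinct molecules of levels $j\le k$ are more than $r_{j+1}$ apart. Hence the procedure acts on each molecule separately, and deleting one molecule does not alter the others.

The charges of a level-$j$ molecule $\gamma$ are at most $r_j$ in modulus. Its data are realized by a label field $y^\gamma$ supported within distance $r_j^2$ of $\gamma$, with $\sum_e|y_e^\gamma|\le r_j^{O(1)}$. To construct it, put the residues on the bad bonds and join the excess charges in each atom by shortest dual paths.

Let $n_b$ be the number of bad bonds of $\gamma$, and $N^*(d)$ the number of its non-neutral $d$-components. Define the *action*

$$S(\gamma)=n_b+\sum_pq_p^2+\sum_{i\ge0}N^*(2^i)\ \ge1.$$

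The next lemma is proved in Appendix C.

**Lemma 4.** *Let $\gamma$ have level $k$.*

*(a) If a 1-form $V$ has the same charges as $y^\gamma$ within distance $r_k$ of $\gamma$, then $S(\gamma)\le C(n_b+\sum_eV_e^2)$.*

*(b) We have $\ln r_k\le CS(\gamma)\ln\beta$. At most $\beta^{Cs}$ molecules of action at most $s$ contain a given plaquette.*

### 3.2 Exchange classes

Take two or four replicas, divided into two equal groups. Let $D$ be the whole plane or a union of squares at mutual distance greater than one. Let $Z$ be the set of plaquettes that touch $\Lambda$ and are not contained in $D$. Let $X$ be the union, over all replicas, of the balls around the sources outside $Z$.

Sort $X\cup Z$ with the parameters

$$s_j=r_j^4,\qquad d_j=r_j^{\,b-5},$$

which are fixed from now on. We require neutrality in every replica, and never remove a component that meets $Z$. The components removed at step $j$ are the *units of level $j$*.

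**Lemma 5.** *Before step $j$, every remaining plaquette lies within $r_j$ of $Z$ or of a molecule of level at least $j$ in some replica.*

*Proof.* First, the part of an atom that has not yet been removed is always neutral. To see this, let $P$ be an $s_j$-component of a unit of level $j$. Atoms of level at most $j$ have diameter at most $r_j^2$, so $P$ contains all the remaining charge of those it meets. The diameter of $P$ is less than $r_{j+1}$, so it meets at most one atom of higher level in each replica. Since $P$ is neutral, it takes a neutral part of that atom.

We now use induction on $j$, the case $j=0$ being clear. Let $p$ be a remaining plaquette farther than $r_{j+1}$ from $Z$ and from all molecules of level greater than $j$. The ball of radius $r_{j+1}/2$ about $p$ meets at most one level-$j$ molecule per replica. By the induction hypothesis, the ball of radius $r_{j+1}/4$ contains at most $4r_j(2r_j+1)^2\le s_j$ remaining plaquettes.

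Since $s_jd_j<r_{j+1}/4$, the $d_j$-component of $p$ stays in this ball. Its $s_j$-components carry only whole remainders of atoms of level at most $j$, so they are neutral. Thus $p$ is removed at step $j$. ∎

Exchanging the data of the two groups inside a unit changes neither $X$ nor the outcome of any neutrality test. It therefore preserves all the units. Such exchanges partition the data configurations in $D$ into *classes*. Data belonging to no unit are called *leftover*. There is no leftover when $D$ is the plane.

The members of a class are indexed by signs $\tau_\Gamma=\pm$, one for each unit $\Gamma$. If the two states of a unit coincide, this only introduces a constant factor. As before, we represent the two states by label fields supported within $r_j^8$ of $\Gamma$ and of total size $r_j^{O(1)}$, where $j$ is the level.

### 3.3 Reduction to a convex model

For 1-forms with one component per replica, put $(g,h)=\beta'\sum_eg_e\cdot h_e$. Norms $\|\cdot\|$, gradients and Hessians refer to this product, and $\|g\|_B$ is the norm on a set $B$ of bonds.

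Suppose the bonds of $D$ are partitioned into *blocks*. Call $g$ *closed* if it agrees on each block with some gradient. A *convex model with constant $\lambda$* is a weight

$$\exp\big(-\tfrac12\|u\|^2-U(u)\big),\qquad u=\nabla\phi-a,\qquad U=\sum_BU_B(u|_B),$$

where $a$ is an arbitrary 1-form, the $U_B$ are smooth with bounded derivatives, and

$$\|U_B''g\|\le\lambda\|g\|_B\quad\text{for all closed }g.\tag{6}$$

Its Hessian in $\nabla\phi$ is at least $1-\lambda$.

For a set $K\subset\Lambda$ of sites, let $\Pi$ be the orthogonal projection onto gradients of functions supported in $K$. Let $E_K$ be the expectation given $\phi$ outside $K$. Define

$$\hat U(u)=-\ln\int_{\operatorname{ran}\Pi}e^{-\frac12\|\xi\|^2-U((1-\Pi)u+\xi)}\,d\xi,\qquad\text{so that}\quad\hat U'=(1-\Pi)E_KU'.$$

The following estimates are proved in Appendix D.

**Lemma 6.** *Let $\lambda$ be below a small absolute constant.*

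*(a) For closed $g$, $\|\hat U''g\|\le\lambda\|g\|$. If $U$ is changed by a term with gradient at most $L$, preserving (6), then $\hat U'$ changes by at most $2L$.*

*(b) Let all blocks have diameter at most $r$. Let $Q$ be a square of radius $R\ge r$ centred in $\Lambda$, such that all bonds touching $Q\cap\Lambda$ belong to the convex model. Let $B_0$ be the set of bonds within $3r$ of the centre. Suppose $|G'g|\le\|g\|_{B_0}$ for all gradients $g$. If $K\supset Q\cap\Lambda$, then for all gradients $g$,*

$$|(E_KG)'g|\le C(r/R)^{3/4}\|g\|.$$

*(c) In the setting of (b), multiply the weight by $e^{H_1+H_2}$, where $\|H_1'\|^2\le L$, $|H_2|\le L$, and neither term depends on $\phi$ in $Q$. The mean of $G$ changes by at most $C\sqrt L\,(r/R)^{3/4}$.*

*(d) The derivative of the mean of $G(\nabla\phi,a)$ under $a\to a+th$ equals $E[\partial_aG\,h+\partial_{\nabla\phi}G\,v]$, for a random gradient $v$ with $\|v\|\le\frac{1+\lambda}{1-\lambda}\|h\|$.*

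For a unit $\Gamma$ of level $j$, let $K_\Gamma$ be the set of sites of $\Lambda$ within $d_j/4$ of $\Gamma$. Put $K_*=\bigcup_\Gamma K_\Gamma$.

**Lemma 7.** *Fix a class, erase its leftover, and allow arbitrary phase shifts $a$ in the replicas. There is a convex model with constant $3\kappa$ whose weight, integrated over $\phi|_{K_*}$, is a constant times the weight of the class integrated over $\phi|_{K_*}$. Neither that constant nor the potentials depend on $a$.*

*Each block is a single bond or is created by a unit of some level $j$. In the second case it lies within $d_j/3$ of that unit, has diameter at most $r_{j+1}/10$, and satisfies $\|U_B'\|\le r_{j+1}^2$.*

*Proof.* We start from single-bond blocks and sum over the signs level by level. The induction hypothesis before step $j$ is as follows. For each value of the remaining signs, with their labels included in $a$, we have a convex model with constant

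$$\lambda_j=2\kappa+\sum_{i<j}r_i^{-1}\le3\kappa.$$

Its blocks have diameter at most $r_j$ and satisfy $\|U_B'\|\le r_j^2$. The potentials depend on a remaining sign only on the bad bonds of its unit. For $j=0$ this is (5).

Let $\Gamma$ have level $j$, and let $B$ be the union of the blocks having a bond that touches $K_\Gamma$. It lies within $d_j/3$ of $\Gamma$ and has diameter at most $2s_jd_j\le r_{j+1}/10$. These sets are disjoint for different units of level $j$, and contain no bad bond of any other remaining unit.

Move the labels of $\Gamma$ from $a$ into the potentials. This shifts their arguments and adds an affine term. We obtain two potentials $U^\pm$ on $B$, both obeying (6) with constant $\lambda_j$. Their difference is a sum of $r_j^{O(1)}$ single-block terms, each with gradient $r_j^{O(1)}$ and located within $2r_j^8$ of $\Gamma$.

Integrate over $K_\Gamma$ and put $\Omega=\hat U^+-\hat U^-$. Then

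$$\Omega=\int_0^1E^t_{K_\Gamma}(U^+-U^-)\,dt,$$

where $E^t$ refers to the potential $tU^++(1-t)U^-$. Lemma 6(a), and Lemma 6(b) with $R=d_j/8$, give

$$\|\Omega'\|\le r_j^{O(1)},\qquad|\Omega'g|\le r_j^{O(1)}d_j^{-3/4}\|g\|_B\quad\text{for gradients }g.$$

Define the new block potential by $e^{-U_B}=e^{-\hat U^+}+e^{-\hat U^-}$. With $p=e^{U_B-\hat U^+}$,

$$U_B''g=p\,(\hat U^+)''g+(1-p)(\hat U^-)''g-p(1-p)(\Omega'g)\,\Omega'.$$

For large $b$ the last term has norm at most $\|g\|_B/r_j$. By Lemma 6(a), (6) therefore holds with $\lambda_{j+1}$. Moreover,

$$\|U_B'\|\le\max_\pm\sup\|(U^\pm)'\|\le Cr_{j+1}r_j^2+r_j^{O(1)}\le r_{j+1}^2.$$

Finally, $U_B$ does not depend on $\phi|_{K_\Gamma}$. We restore these variables with the purely Gaussian weight, which multiplies the integral by a constant. ∎

The construction involves only bonds near the units. It is unaffected by additional weights on other bonds.

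### 3.4 Insensitivity to the boundary condition

Put $r=r_k$ and $R=r^{b/2}$. Suppose that $D$ has total perimeter at most $r^2R$. Consider the class of a configuration with no molecule of level at least $k$ within $2r$ of $D$. By Lemma 5, all units have level less than $k$, and the leftover lies within $r$ of $Z$.

Let $\mu$ be the convex model of Lemma 7 on the bonds of $D$. Fix arbitrary spins outside $D$. Let $\tilde\mu$ be obtained from $\mu$ by restoring the leftover and the cosine weights of the bonds leaving $D$. Thus $\tilde\mu$ represents the true conditional weight of the class.

**Lemma 8.** *Let $B_0$ be the set of bonds within $3r$ of a site of $\Lambda$ at distance at least $2R$ from $Z$. If $|G'g|\le r^{O(1)}\|g\|_{B_0}$ for all gradients $g$, then, uniformly in $a$,*

$$|\tilde\mu(G)-\mu(G)|\le r^{O(1)}R^{-1/4}.$$

*Proof.* Represent the leftover by its residues and by dual paths running to the nearest plaquette of $Z$. Restoring it shifts $a$ and replaces $W_0$ by $W_y$ on some single-bond blocks. This alters $r^{O(1)}R$ blocks near $Z$, each by a term with gradient $r^{O(1)}$. The sum of these terms defines $H_1$, with $\|H_1'\|^2\le r^{O(1)}R$.

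The bonds leaving $D$ give a factor $e^{H_2}$ with $|H_2|\le C\beta r^2R$. This bound survives the average over the global rotation of each square of $D$ contained in $\Lambda$. Now apply Lemma 6(c). ∎

### 3.5 Confinement of vortices

**Proposition 9.** *Uniformly in $\Lambda$, the disorder-averaged probability that $\gamma$ is a molecule is at most $2e^{-cS(\gamma)/\delta}$. Consequently, for any fixed $\alpha$ and sufficiently small $\delta\ln\beta$,*

$$[\operatorname{Prob}(p\text{ lies in a molecule of level}\ge k)]\le r_k^{-\alpha}\quad\text{for all }p,k.\tag{7}$$

*Proof.* Let $\gamma$ have level $k$, and let $P(A)$ be its probability for disorder $A$. By symmetry, $P(-A)$ is the probability of the molecule $-\gamma$ with opposite data. We bound $P(A)P(-A')$ using two replicas with disorders $A$ and $A'$.

*Localization.* Take $r$ and $R$ as in Section 3.4. Surround each plaquette of $\gamma$ by a square of radius $3R$. Whenever two squares are at distance at most one, replace them by a smallest square containing both. The resulting region $D$ has perimeter at most $CrR$ and lies within $CrR\ll r_{k+1}$ of $\gamma$.

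Suppose the first replica contains $\gamma$ and the second contains $-\gamma$. Subtract $h=(y^\gamma,-y^\gamma)$ from the labels. The class of the resulting configuration satisfies the assumptions of Section 3.4.

For such a class and fixed outside spins, let $\mathcal Z_t$ be its weight with phase shifts $a+th$, where $a=(A,A')$. By the last bound in (5), the configurations obtained by adding $h$ to the members of the class have total weight at most $e^{-c\beta n_b}\mathcal Z_1$. Distinct classes are disjoint events, so

$$P(A)P(-A')\le e^{-c\beta n_b}\sup\mathcal Z_1/\mathcal Z_0,\tag{8}$$

where the supremum is over these classes and the outside spins.

The derivative of $\ln\mathcal Z_t$ is the $\tilde\mu$-mean of $(h,u+U'(u))$. This is a sum of $r^{O(1)}$ observables to which Lemma 8 applies. Let $\Phi(a)$ be the logarithm of the partition function of $\mu$. For large $b$ we obtain

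$$\ln(\mathcal Z_1/\mathcal Z_0)\le\Phi(a+h)-\Phi(a)+1.\tag{9}$$

*Energy.* The form $h$ is closed. Indeed, by Lemma 5 a unit of level $j<k$ lies within $r_j$ of molecules of level at least $j$, and these are more than $r_{j+1}$ from $\gamma$. Its block therefore lies in a square that does not meet $\gamma$, and (F) applies.

Let $\Pi$ project onto all gradients on $D$, and put $V=(1-\Pi)h$. Then $\Phi(a+h)=\Phi(a+V)$. Up to a constant, $\Phi(a)=-\frac12\|(1-\Pi)a\|^2-\hat U(-a)$, so Lemma 6(a) gives

$$\|\Phi''V+V\|\le3\kappa\|V\|\quad\text{everywhere}.$$

The function $\Phi$ is symmetric under exchange of the replicas, while $V$ is antisymmetric. Hence $(\Phi',V)=0$ at the point $(A,A)$, and

$$\Phi(a+V)-\Phi(a)\le2\|V\|\,\|A-A'\|-\tfrac13\|V\|^2\le6\|A-A'\|^2-\tfrac16\|V\|^2.$$

Combining this with (8), (9) and Lemma 4(a), we find

$$P(A)P(-A')\le\exp\Big(-c_1\beta S(\gamma)+6\beta'\sum_e(A_e-A_e')^2\Big).\tag{10}$$

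*Disorder.* Let $\mathcal A=\{A:P(A)\ge e^{-c_1\beta S/4}\}$. By (10), the Euclidean distance between $\mathcal A$ and $-\mathcal A$ is at least $c\sqrt S$. If $\mathcal A$ is nonempty, the function $\operatorname{dist}(A,-\mathcal A)-\operatorname{dist}(A,\mathcal A)$ is odd, 2-Lipschitz, and at least $c\sqrt S$ on $\mathcal A$. By Gaussian concentration, $\mathcal A$ has probability at most $e^{-cS/\sigma}$.

This proves the first claim. Summing over molecules with Lemma 4(b) gives (7). ∎

## 4. QLRO in the GRPXY model

### 4.1 The thermodynamic limit

We first transfer observables to the convex model. Let $G$ be a smooth function of the spins in a box of side $\ell$. Assume that it is invariant under rotations of each replica and that $|\partial G/\partial\theta_x|\le C\ell^{-2}$.

In a given class, let $\hat G(\phi,a)$ be the mean of $G$ given $\phi$ outside $K_*$. Let $B_G$ be the union of the blocks that touch the box. Put

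$$\zeta^2=\ell^{-4}\sum_Br_{j(B)+1}^{\,C_1},$$

where the sum runs over the blocks in $B_G$ created by units, $j(B)$ is the level of the creating unit, and $C_1$ is a large absolute constant.

**Lemma 10.** *The conditional variance of $G$ is at most $\zeta^2$. The derivative of $\hat G$ along $(\dot\phi,\dot a)=(f,h)$ differs from the conditional mean of $G'f$ by at most $\zeta\|\nabla f-h\|_{B_G}$.*

*Proof.* Given $\phi$ outside $K_*$, the fields and signs in different blocks are independent. Those in a block $B$ can change $G$ by at most $C\ell^{-2}r_{j(B)+1}^2$. The Efron–Stein inequality gives the first claim.

Since $\hat G$ does not depend on $\phi|_{K_*}$, we may replace $f$ by $f+f_1$, where $f_1$ is supported in $K_*$ and $\nabla f_1=-\Pi(\nabla f-h)$. Here $\Pi$ refers to $K_*$ and acts block by block. The variation of $u$ becomes $g=(1-\Pi)(\nabla f-h)$. The derivative of $\hat G$ is the conditional mean of $G'(f+f_1)$, minus the covariance of $G$ with the variation of $\sum_e W_{y_e}$.

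On $B$ we have $|f_1|\le r_{j(B)+1}\|\nabla f_1\|_B$. By (5), the variation of $\sum_e W_{y_e}$ is $(u,g)$ plus independent block terms bounded by $r_{j(B)+1}^{O(1)}\|g\|_B$. The term $(u,g)$ is conditionally constant. Both error terms are therefore at most

$$\sum_B\ell^{-2}r_{j(B)+1}^{O(1)}\|\nabla f-h\|_B,$$

and Cauchy–Schwarz concludes the proof. ∎

*Proof of Theorem 1(i).* By uniform approximation we may take $F$ smooth. Let $k$ be large, and let $D$ be the square of radius $3R$ about the support of $F$. Take two replicas with the same disorder, in squares $\Lambda,\Lambda'$ that contain a neighbourhood of $D$. Put $G=F(\theta)-F(\theta')$.

By (7), the assumptions of Section 3.4 fail with averaged probability at most $Cr_k^{\,b-\alpha}$. In each class where they hold, exchange symmetry gives $\mu(\hat G)=0$. Lemmas 8 and 10 then give

$$\big[\,|\langle F\rangle_\Lambda-\langle F\rangle_{\Lambda'}|\,\big]\le C_F\big(r_k^{O(1)-b/8}+r_k^{\,b-\alpha}\big),$$

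which tends to zero as $k\to\infty$. ∎

The convergence depends only on the distance to the boundary of $\Lambda$, and it extends to several replicas by taking products. The limiting state $\mathbf E=[\langle\cdot\rangle]$ is thus invariant under lattice translations and reflections.

### 4.2 A variance inequality with the spin-wave constant

Write $|\partial F|_{-1}=\sup\{F'f:\sum_e|\nabla_ef|^2\le1\}$.

**Proposition 11.** *Let $F$ be a real Lipschitz function of $\nu\in\{1,2\}$ replicas in a box of side $\ell$. Assume that it is invariant under rotations of each replica and that $|\partial F/\partial\theta_x|\le C\ell^{-2}$. Suppose $|\partial F|_{-1}\le\mathcal M$, where $\mathcal M$ is continuous, local and rotation invariant. Then, in infinite volume,*

$$[\langle F^2\rangle-\langle F\rangle^2]\le(1+20\kappa)\,T\,\mathbf E\mathcal M^2+T^2\ell^{-2},\tag{11}$$

$$[\langle F\rangle^2]-[\langle F\rangle]^2\le(1+20\kappa)\,\nu\sigma\,\mathbf E\mathcal M^2+T^2\ell^{-2}.\tag{12}$$

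*Proof.* By mollification and Theorem 1(i), it suffices to treat smooth $F$ in a finite $\Lambda$. Take two groups of $\nu$ replicas with the same disorder, and let $D$ be the plane. Let $G$ be the difference of the values of $F$ in the two groups. By exchange symmetry, $G$ has mean zero in every class.

Lemma 5 and (7), with $\alpha$ large, give

$$[\langle\zeta^2\rangle]\le C\ell^{-2}\sum_jr_{j+1}^{C_1+2}\,r_j^{-\alpha}\le T^4\ell^{-2}.\tag{13}$$

In each class, apply the Brascamp–Lieb inequality to $\hat G$ in the convex model of Lemma 7. Using Lemma 10 and summing over classes,

$$2(\langle F^2\rangle-\langle F\rangle^2)=\langle G^2\rangle\le\langle\zeta^2\rangle+\frac1{1-3\kappa}\big\langle(\sqrt T\,|\partial G|_{-1}+\zeta)^2\big\rangle.$$

Since $\langle|\partial G|_{-1}^2\rangle=2\langle|\partial F|_{-1}^2\rangle$, this and (13) prove (11).

Next vary the disorder by $\dot A$ in one group and by $-\dot A$ in the other, with $\sum_e\dot A_e^2=1$. The derivative of $\langle G\rangle$ is $2\partial_{\dot A}\langle F\rangle$. The variation of the class probabilities contributes nothing, because all class means vanish. Lemmas 6(d) and 10 give

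$$2|\partial_{\dot A}\langle F\rangle|\le\frac{1+3\kappa}{1-3\kappa}\sqrt{2\nu}\,\langle|\partial G|_{-1}\rangle+C\sqrt\beta\,\langle\zeta\rangle.$$

The Gaussian Poincaré inequality in $A$, together with (13), now proves (12). ∎

### 4.3 The susceptibilities

For the spin susceptibility, put $\psi=e^{i\theta}$ and $\vartheta=T+\sigma$. For the overlap, put $\psi=e^{i(\theta^{(1)}-\theta^{(2)})}$ and $\vartheta=2T$. In both cases $\eta^{\rm sw}=\vartheta/2\pi$. Below, $o(1)$ tends to zero with $\delta\ln\beta$, uniformly in the scale.

On a box of side $\ell=2^n$, let $w_0=\ell^{-2}$. Let $w_1,w_2,w_3$ be the three Haar functions with values $\pm\ell^{-2}$ on its quadrants. Define

$$M_i=\sum_xw_i(x)\psi_x,\qquad M=(M_1,M_2,M_3),\qquad Y=(|M_0|^2+|M|^2)^{1/2}.$$

Put $m_n^2=\mathbf E|M_0|^2=\chi(\ell)/\ell^2$, so that $m_0=1$. Parseval's identity and translation invariance give

$$\mathbf EY^2=m_{n-1}^2,\qquad\Delta_n:=\mathbf E|M|^2=m_{n-1}^2-m_n^2.$$

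We bound $\Delta_n$ through the rotation-invariant observables

$$F_i=\overline{M_0}M_i/Y\quad(i=1,2,3),\qquad F_4=|M|^2/Y.$$

They satisfy $\sum_{i=1}^4|F_i|^2=|M|^2$. Each $w_i$ with $i\ge1$ is odd under a reflection of the box, so $\mathbf EF_i=0$ for $i\le3$. For the overlap, exchanging the two replicas also gives $\langle\operatorname{Im}F_i\rangle=0$ for every $A$.

*Gradients.* Let $\mathcal R_j^2$ be the average of $|M|^2$ over the dyadic sub-boxes of side $2^j$, and put $\mathcal R=\sum_{j=1}^n2^{j-n}\mathcal R_j$. Then $|M|\le\mathcal R$ and

$$\mathbf E\mathcal R^2\le2\Sigma_n,\qquad\Sigma_n:=\sum_{j=1}^n2^{j-n}\Delta_j.$$

Consider a variation $\dot\psi=if\psi$ with $\sum|\nabla f|^2\le1$. By rotation invariance we may assume that $f$ has mean zero on the box. In the Haar expansion of $\psi-M_0$, the term of scale $j$ has Euclidean norm $\ell\mathcal R_j$ and mean zero on each sub-box of side $2^j$. For $j<n$ the $w_i$ are constant on those sub-boxes. The discrete Poincaré inequality on them, and on the whole box for $j=n$, gives

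$$\dot M_0=O(\mathcal R),\qquad\dot M_i=iM_0\sum_x w_i(x)f(x)+O(\mathcal R).$$

The functions $F_i$ and $Y$ are homogeneous of degree one in $(M_0,M)$ and smooth away from the origin. Their differentials thus differ from their values at $(M_0,0)$ by $O(|M|/Y)$. With $\nu$ the number of replicas, it follows that

$$|\partial\operatorname{Im}F_i|_{-1}\le\sqrt\nu\,|M_0|\,|w_i|_{-1}+C\mathcal R\qquad(i\le3).$$

The corresponding norms for $\operatorname{Re}F_i$, $F_4$ and $Y$ are at most $C\mathcal R$.

*Variances.* Put $g_n=\sum_{i=1}^3|w_i|_{-1}^2$, which is bounded in $n$. Apply both (11) and (12) to each observable, except that (11) alone suffices for $\operatorname{Im}F_i$ in the overlap case. We obtain

$$\Delta_n-(\mathbf EF_4)^2\le(1+25\kappa)\,\vartheta g_nm_n^2+C\delta\Sigma_n+CT^24^{-n},\tag{14}$$

$$\operatorname{Var}Y\le C\delta\Sigma_n+CT^24^{-n}.\tag{15}$$

Since $|M|/Y\le(|M|+|Y-\mathbf EY|)/\mathbf EY$, we also have

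$$(\mathbf EF_4)^2\le\Delta_n\,\mathbf E\frac{|M|^2}{Y^2}\le2\Delta_n\frac{\Delta_n+\operatorname{Var}Y}{m_{n-1}^2-\operatorname{Var}Y}.\tag{16}$$

*Two crude bounds.* We need

$$\Delta_1\le C\delta\ln\beta,\qquad\Delta_n\le C\Delta_{n-1}\quad(n\ge2).\tag{17}$$

For the first, use the normalized measure on the angles. Positivity of relative entropy gives $\beta\langle\mathcal H\rangle\le-\ln\mathcal Z$. Restricting the partition function $\mathcal Z$ to $|\theta_x|\le\sqrt T$ yields $[\langle\mathcal H\rangle]\le C|\Lambda|\,\delta\ln\beta$. Now use $1-\cos\nabla\theta\le2(1-\cos(\nabla\theta-A))+A^2$ and let $\Lambda\uparrow\mathbb Z^2$.

For the second, each $M_i$ with $i\ge1$ is a bounded linear combination of differences between the averages of $\psi$ on adjacent boxes of side $2^{n-2}$. By translation invariance, each such difference has mean square at most $C\Delta_{n-1}$.

*Induction.* Suppose that $\Delta_j\le C_2\vartheta m_{j-1}^2$ for all $j<n$, where $C_2=1+2\sup_jg_j$. For small $\vartheta$ this implies

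$$4^{-n}\le m_{n-1}^2,\qquad\Sigma_n\le\Delta_n+C\vartheta m_{n-1}^2.$$

By (17), $\Delta_n=o(1)m_{n-1}^2$. Then (15) gives $\operatorname{Var}Y=o(1)m_{n-1}^2$, and (16) gives $(\mathbf EF_4)^2=o(1)\Delta_n$. Inserting these bounds in (14),

$$\Delta_n\le\big((1+25\kappa)g_n+o(1)\big)\,\vartheta\,m_{n-1}^2.\tag{18}$$

This closes the induction, so (18) holds for all $n$.

Finally, $|w_i|_{-1}^2$ is the variance of $\sum w_i\varphi$ for the lattice free field $\varphi$ of unit stiffness. Parseval's identity gives

$$\sum_{j=1}^ng_j=\frac1{2\ell^4}\sum_{x,z}\rho(x-z)=\frac{\ln\ell}{2\pi}+O(1),$$

where $x,z$ run over the box. Multiplying the bounds (18) for $m_j^2/m_{j-1}^2$, we find

$$\chi(\ell)/\ell^2=m_n^2\ge c\,\ell^{-(1+25\kappa+o(1))\vartheta/2\pi}.$$

Taking $\kappa\le\varepsilon/50$ completes the proof of Theorem 1. ∎

## 5. Conclusions

We have studied the GRPXY model for small $(T+\sigma)\ln(1/T)$. The results are as follows.

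1. The model has QLRO, and the random spin-wave values (2) are asymptotically exact. This holds in particular along every ray $\sigma/T=\text{const}$ as $T\to0$. The low-temperature agreement observed numerically in [1] thus becomes a theorem in the limit of weak disorder.
2. Weak disorder does not destroy the phase, which answers the question raised in [4,6]. The reentrant line $T\approx\sigma$ of [2] is excluded. At weak disorder, any loss of QLRO on cooling must occur below $e^{-c/\sigma}$.
3. Whenever the exponents exist, $2\eta_s-\eta_o\ge\sigma/\pi$ for all $T$ and $\sigma$, by Proposition 2. This is one half of the approximate equality found in [1].

The lower bounds concern the susceptibilities, not $G_\#(x)$ at each point, and they determine the exponents only to leading order. We have not treated $T=0$, periodic boundary conditions, or the cosine distribution of phase shifts also considered in [1].

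## Appendix A. Notations

The bonds of the model are those with an endpoint in $\Lambda$. All 1-forms vanish on the other bonds. A gradient is $\nabla f$ with $f=0$ outside $\Lambda$. The bonds of $D$ are the bonds of the model with both endpoints in $D$. On a square of $D$ contained in $\Lambda$, the field $\phi$ is taken modulo constants. Lattice distances use the maximum norm. For a function $w$ of zero sum, $|w|_{-1}=\sup\{\sum wf:\sum|\nabla f|^2\le1\}$.

Constants $c,C$ may depend on $\kappa$ and $b$, but not on $T$, $\sigma$, $\Lambda$ or the scale. Since $r_j\ge\beta$ is large, they can be absorbed into $r_j^{O(1)}$.

We use the following standard facts [18]. Suppose a probability density $e^{-H}$ on a Euclidean space has $H''\ge k>0$. Then

- $\operatorname{Var}F\le k^{-1}E\|F'\|^2$;
- $\ln Ee^{F-EF}\le\operatorname{Lip}(F)^2/2k$;
- under any measure of relative entropy $\mathcal S$, the mean of $F$ differs from $EF$ by at most $\operatorname{Lip}(F)\sqrt{2\mathcal S/k}$.

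## Appendix B. Decomposition of the bond weight

We prove Lemma 3. Define

$$J(z)=\max_\omega\Big(1-\cos\omega-\tfrac{1+\kappa}2(\omega-z)^2\Big).$$

The maximizer is given by the diffeomorphism $z=\omega-\sin\omega/(1+\kappa)$. Hence $J$ is smooth, even and periodic, with $J(0)=0$ and

$$J(z)\ge1-\cos z,\qquad J''+1+\kappa=\frac{(1+\kappa)^2}{1+\kappa-\cos\omega}.$$

Since $J''(0)=1+1/\kappa$, we can choose $z_0\in(0,\pi)$ with $J''\ge1/\kappa$ on $[-z_0,z_0]$. Put

$$\mathcal N(\omega)=\int_{\mathbb R}\exp\Big(-\beta\big(J(z)+\tfrac{1+\kappa}2(\omega-z)^2-1+\cos\omega\big)\Big)dz.$$

The expression multiplying $-\beta$ is uniformly convex in $z$ and has minimum zero. By Laplace's method, $\sqrt\beta\,\mathcal N$ converges in $C^2$ to a positive periodic function.

Cut $\mathbb R$ into the intervals $2\pi m+[-z_0,z_0]$ and, in each gap, $\lceil(2\pi-2z_0)\beta\rceil$ equal intervals. Let $\mathcal Y$ be the set of midpoints, and write $y+I_y$ for the interval with midpoint $y$. Then (4) holds with

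$$e^{-W_y(u)}=\frac1{\mathcal N(u+y)}\int_{I_y}e^{-\beta J(y+z)-\beta'(u-z)^2/2}\,dz.$$

With averages taken under the normalized integrand,

$$W_y'=\beta'u-\beta'Ez+(\ln\mathcal N)',\qquad W_y''=\beta'-\beta'^2\operatorname{Var}z+(\ln\mathcal N)''.$$

On the long intervals, convexity gives $\operatorname{Var}z\le\kappa/\beta'$. On the short ones, $\operatorname{Var}z\le\beta^{-2}$. This proves the first two bounds in (5).

For the third, take a short interval and restrict the integral defining $W_0$ to $I_y$. There $\beta J(z)\le1$, while $J(y+z)\ge1-\cos z_0$. Ratios of values of $\mathcal N$ are bounded, and the claim follows. ∎

## Appendix C. Energy and entropy of molecules

We prove Lemma 4. Let $n$ be the number of plaquettes of $\gamma$. A source has a bad bond or has $|q_p|\ge2\pi$, so $n\le C(n_b+\sum q_p^2)$. Every $d$-component with $d\ge1$ has charge in $2\pi\mathbb Z$.

(a) We have $\sum q_p^2\le8\sum V_e^2$. It remains to count the non-neutral $d$-components for $d=2^i<r_k$. Those with $d<16$ number at most $4n$.

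For a non-neutral component of diameter at most $d$, take a linear cutoff equal to one within $d/4$ of it and zero beyond $d/2$. Its Dirichlet energy is bounded. Summation by parts shows that $\sum V_e^2\ge c$ over the bonds where the cutoff varies. These bonds are at distance comparable to $d$ from $\gamma$, so each is used a bounded number of times. Such components therefore number at most $C\sum V_e^2$.

For the others, let $P_0=\gamma$, and let $P_i$ be a maximal $2^i$-separated subset of $P_{i-1}$. Every point of $\gamma$ lies within $2^{i+1}$ of $P_i$. A $d$-component of diameter greater than $d$ has two points at a distance in $(d,2d]$. It thus contains two distinct points of $P_{i-3}$ at distance less than $4d$, and hence a point of $P_{i-3}\setminus P_{i+2}$. Summed over $i$, there are at most $5n$ such components.

(b) Let $N_j$ be the number of $r_j$-components of $\gamma$. For $j<k$, no $r_{j+1}$-component was removed at step $j$, so

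$$N_{j+1}\le n/r_j+N^*(r_j).$$

Since $N^*$ is nonincreasing, $\sum_jN^*(r_j)\ln r_j\le C\sum_iN^*(2^i)$. Therefore

$$n\ln r_0+\sum_{j=0}^kN_j\ln r_{j+1}\le CS(\gamma)\ln\beta.$$

This bounds $\ln r_k$. Joining components scale by scale also gives a spanning tree of $\gamma$ whose edge vectors $z$ satisfy $\prod|z|\le\beta^{CS}$.

There are at most $4^n$ rooted tree shapes, and $\sum_{z\ne0}|z|^{-3}<\infty$. Hence at most $\beta^{Cs}$ supports with $S\le s$ contain a given plaquette. Each carries at most $(8\beta)^{4n}$ choices of residues and $e^{Cs}$ choices of charges. ∎

## Appendix D. Estimates for convex models

We prove Lemma 6. Write $u=\bar u+\xi$ with $\bar u=(1-\Pi)u$. The conditional law of $\xi$ is the stationary law of

$$d\xi=-\big(\xi+\Pi U'(\bar u+\xi)\big)dt+\sqrt2\,d\mathcal B,$$

where $\mathcal B$ is Brownian motion on $\operatorname{ran}\Pi$. By (6), this dynamics contracts at rate at least $1-\lambda$.

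Let $g$ be closed. We may replace it by $(1-\Pi)g$, which is still closed. Differentiating the stationary solution with respect to $\bar u$ in the direction $g$, at fixed noise, gives a stationary process

$$v_t=-\int_{-\infty}^te^{s-t}\,\Pi z_s\,ds,\qquad z_s=U''(u_s)(g+v_s).\tag{19}$$

It satisfies $\|g+v\|\le\|g\|/(1-\lambda)$ and $(E_KG)'g=E\,G'(g+v)$.

(a) Jensen's inequality in (19) gives $E\|v\|^2\le E\|\Pi z\|^2$. Since $\hat U''g=(1-\Pi)Ez$ and $g\perp v$,

$$\|\hat U''g\|^2\le E\|z\|^2-E\|\Pi z\|^2\le\lambda^2\big(\|g\|^2+E\|v\|^2\big)-E\|v\|^2\le\lambda^2\|g\|^2.$$

For the second claim, run the two dynamics with the same noise. They stay within $L/(1-\lambda)$ of each other, so the forces differ by at most $L+\lambda L/(1-\lambda)\le2L$.

(b) Further conditioning multiplies Lipschitz constants by at most $1/(1-\lambda)$, so we may take $K=Q\cap\Lambda$. This is a rectangle of bounded aspect ratio. The standard Green function estimate, obtained by reflection, gives $|\Pi(e,e')|\le C(1+|e-e'|)^{-2}$.

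Put $\varrho_e=r+\operatorname{dist}(e,\text{centre})$ and $w=\varrho^{-3/4}$. Following Stein [19], the kernel $|w_e/w_{e'}-1|\,|\Pi(e,e')|$ passes the Schur test with the function $\varrho^{-1}$. Hence $\|w\Pi z\|\le C\|wz\|$ with an absolute constant. The weight varies by a bounded factor on each block, so (19) gives

$$\sup_t\|wv_t\|\le C\lambda\sup_t\|w(g+v_t)\|.$$

For small $\lambda$ this implies $\|w(g+v_t)\|\le2\|wg\|$.

Now $g$ is the gradient of a function that is harmonic in $K$ and vanishes outside $\Lambda$. If $\Lambda\subset Q$, then $g=0$. Otherwise, odd reflection and the interior estimate for harmonic functions give $\|g\|_{\{e\}}\le C\|g\|/R$ within $R/2$ of the centre. Thus $\|wg\|\le CR^{-3/4}\|g\|$, and

$$\|g+v\|_{B_0}\le C(r/R)^{3/4}\|g\|.$$

(c) Let $\mathcal S$ be the relative entropy of the new measure with respect to the old one. By Jensen's inequality, it is at most the change in the mean of $H_1+H_2$. Appendix A then gives $\mathcal S\le2\sqrt{L\mathcal S}+2L$, so $\mathcal S\le8L$. Both measures have the same conditional law in $Q$. Apply the entropy bound of Appendix A to $E_{Q\cap\Lambda}G$, whose Lipschitz constant is bounded by (b).

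(d) Let $\Pi$ project onto all gradients. The response $v$ of $\nabla\phi$ solves $\dot v=-v+\Pi h-\Pi U''(v-h)$. The adjoint of (6) is $\|\Pi U''h\|\le\lambda\|h\|$ for every $h$. Hence $(1-\lambda)\sup_t\|v_t\|\le(1+\lambda)\|h\|$. ∎
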